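\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ul}[1]{\underline{#1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\BPn}{\mathrm{BP}\langle n\rangle}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\rk}{\mathrm{rk}_p}
\newcommand{\tE}[1]{\widetilde{E}\mc{#1}}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\type}{type}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\newtheorem{rmk}[equation]{Remark}
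\numberwithin{equation}{section}

\title{Smashing localizations and chromatic convergence for compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a compact Lie group and $p$ a prime. A function $\ul n$ which assigns a chromatic height to each closed subgroup of $G$ determines a $G$-spectrum $E(\ul n)$. We show that $E(\ul n)$-localization is smashing if and only if $\ul n$ is upper semicontinuous and satisfies explicit inequalities indexed by abelian subquotients of $G$. The same conditions classify the thick tensor ideals of finite $p$-local $G$-spectra, and so determine the Balmer spectrum for every compact Lie group. We also prove chromatic convergence for all equivariant suspension spectra. For the trivial group this answers a question of Barthel: every $p$-local suspension spectrum is the limit of its chromatic tower.
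\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The large scale structure of $p$-local stable homotopy theory is described by the Thick Subcategory Theorem of Hopkins-Smith \cite{HS}, and by the Smash Product and Chromatic Convergence Theorems of Hopkins-Ravenel \cite{Ravenel}. Behrens and Carlisle \cite{BC} established analogs of the last two for genuine $A$-spectra, where $A$ is a finite abelian $p$-group. In this paper we prove sharp analogs of all three for an arbitrary compact Lie group $G$.

The thick tensor ideals of finite $G$-spectra are encoded by the Balmer spectrum. For finite $G$, its points were found by Balmer and Sanders \cite{BS}. Its topology was computed for finite abelian groups by Barthel, Hausmann, Naumann, Nikolaus, Noel and Stapleton \cite{six}, and for certain non-abelian $2$-groups by Kuhn and Lloyd \cite{KL}. The case of a general finite group was recently settled in preprints of OpenAI \cite{OAI} and of Burklund, Hausmann, Levy and Meier \cite{BHLM}, the latter by way of an equivariant periodicity theorem. For compact Lie groups, Barthel, Greenlees and Hausmann \cite{BGH} found the points. They computed the topology when $G$ is abelian, and when $p$ lies outside a finite set of primes depending on $G$.

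Equivariant smash product theorems were proved by Carrick \cite{Carrick} for cyclic $p$-groups, by Balderrama \cite{Balderrama} for a particular tower when the group is elementary abelian, and then in \cite{BC} for all finite abelian $p$-groups. The convergence theorem of \cite{BC}, credited there to Balderrama, Carrick and Hahn, applies to finite $A$-spectra. It rests on Hahn's proof that the chromatic tower of $\Sigma^\infty_+BA$ converges.

Let $\Sub(G)$ be the space of closed subgroups of $G$. A \emph{height function} is a conjugation invariant function
$$ \ul n: \Sub(G) \to \{-1,0,1,\ldots,\infty\}. $$
It determines a $G$-spectrum $E(\ul n)$, whose acyclics are those $X$ for which $\Phi^HX$ is $E(\ul n(H))$-acyclic for every $H$. We call $\ul n$ \emph{admissible} if it is upper semicontinuous and
$$ \ul n(K) \le \ul n(H) + \rk\,\pi_0(H/K) $$
whenever $K \trianglelefteq H \le G$, the quotient $H/K$ is abelian, and $\pi_0(H/K)$ is a $p$-group. Our first main result (Theorem~\ref{thm:smash}) is that the following are equivalent:
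\begin{enumerate}
\item $\ul n$ is admissible;
\item for each $H$ with $\ul n(H)<\infty$, some finite $E(\ul n)$-acyclic $F$ has $\Phi^HF$ of type exactly $\ul n(H)+1$;
\item $E(\ul n)$-localization is smashing.
\end{enumerate}
The equivalence of (1) and (2) determines the Balmer spectrum for every compact Lie group at every prime (Corollary~\ref{cor:thick}). For finite groups this equivalence is the theorem of \cite{OAI} and \cite{BHLM}, and (3) follows from it quite formally. Our proof does not use those papers, and it gives a short new proof of the finite case.

The chromatic tower of a suspension $G$-spectrum is governed by the towers of infinite non-equivariant suspension spectra. Hopkins and Ravenel proved that suspension spectra are harmonic \cite{HR}. Barthel \cite{Barthel} proved chromatic convergence for connective spectra of finite projective $\BP$-dimension, and asked whether it holds for all suspension spectra. To our knowledge this question has remained open. Our second main result (Theorem~\ref{thm:susp}) is that for every pointed space $Z$,
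$$ \Sigma^\infty Z_{(p)} \xrightarrow{\simeq} \varprojlim_n L_n\Sigma^\infty Z. $$
Moreover, $\pi_j\Sigma^\infty Z_{(p)} \to \pi_jL_n\Sigma^\infty Z$ is injective for $j \le n$, and this range is optimal. We deduce (Theorem~\ref{thm:conv}) that, for a non-decreasing sequence of admissible height functions $\ul n_i$ each taking finitely many values, the associated tower converges for all suspension $G$-spectra if and only if $\min_H \ul n_i(H) \to \infty$. In that case it also converges for all finite $G$-spectra.

We indicate where the ideas come from. The use of Tate vanishing to produce finite complexes goes back to \cite{BS}. After smashing with $\MU$, Quillen's projective bundle argument reduces such vanishing to abelian groups; see \cite{MNN}, and its use in \cite{BHLM}. The difficulty is to return from $\MU$ to the sphere, which \cite{BHLM} do by means of a descent theorem of Burklund. We use instead a counting argument, based on the polynomial growth of Ravenel's spectra $X(q)$, followed by J.~Smith's idempotents as employed by Kuhn and Lloyd \cite{KL}. Our proof of convergence follows the Adams filtration strategy of Hopkins-Ravenel. The new step is to apply Wilson's splitting theorem to the Brown-Comenetz dual of the chromatic tower of $\MU$. Wilson's spaces are also the unstable input of \cite{HR} and \cite{Barthel}.

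\subsection*{Organization of the paper}

Section~\ref{sec:height} sets up height functions and recalls what we need from \cite{BGH}. In Section~\ref{sec:finite} we construct finite $G$-spectra with prescribed types. The Smash Product Theorem is proved in Section~\ref{sec:smash}. Chromatic convergence is the subject of Section~\ref{sec:conv}, whose first two subsections are non-equivariant and can be read on their own. Section~\ref{sec:O2} works out the case of $G = O(2)$.

\subsection*{Notation and conventions}

All spectra are $p$-local, all subgroups are closed, and a \emph{finite} spectrum is a compact object. The (co)homology of a pointed space is reduced. Non-equivariant spectra are regarded as $G$-spectra by inflation.
\begin{align*}
\Sp^G & = \text{the $\infty$-category of genuine $G$-spectra, with unit $S$} \\
\Phi^HX & = \text{the $H$-geometric fixed points of $X$, as a spectrum} \\
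WH & = N_G(H)/H \\
\mc P & = \text{the family of proper subgroups of the ambient group} \\
\mc F_{\subseteq K} & = \text{the family of subgroups which are subconjugate to $K$} \\
a_V & = \text{the inclusion $S^0 \to S^V$, for a representation $V$} \\
L_n,\ L_n^f & = \text{$E(n)$-localization and its finite variant} \\
\Gamma_nX & = \text{the fiber of $X \to L_nX$}
\end{align*}
We put $K(0) = H\QQ$, $K(\infty) = H\FF_p$, $E(-1) = \ast$ and $E(\infty) = S$. Thus $L_{-1} = L^f_{-1} = \ast$, and $L_\infty = L^f_\infty$ is the identity. The functors $\Phi^H$ are symmetric monoidal, preserve colimits, and jointly detect equivalences (see \cite[Sec.~2]{BGH}). We use these facts without comment, as well as the descending chain condition for closed subgroups.

\section{Height functions and the Balmer spectrum}\label{sec:height}

\subsection*{The space of subgroups}

With the Hausdorff metric, $\Sub(G)$ is compact \cite[Sec.~5.6]{tD}. By the theorem of Montgomery-Zippin \cite{MZ}, each subgroup $L$ has a neighborhood which consists of subgroups subconjugate to $L$. Applying this to the complement of an open set gives the following.

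\begin{lem}\label{lem:cover}
Let $K$ be a compact Lie group and $\mc U$ a neighborhood of $K$ in $\Sub(K)$. There are finitely many proper subgroups $L_1,\ldots,L_s$ of $K$ such that every subgroup which is not subconjugate to one of them lies in $\mc U$.
\end{lem}

\subsection*{Types of finite $G$-spectra}

For finite $F \in \Sp^G$, let $\type_F(H) \in \{0,1,\ldots,\infty\}$ be the type of $\Phi^HF$. Thus $K(i)_*\Phi^HF \neq 0$ if and only if $\type_F(H)$ is finite and at most $i$.

\begin{thm}[Barthel-Greenlees-Hausmann {\cite[Thms.~1.3, 1.4]{BGH}}]\label{thm:BGH}\quad
\begin{enumerate}
\item The function $\type_F$ is locally constant on $\Sub(G)$.
\item A thick tensor ideal $\mc I$ of finite $G$-spectra is determined by the function $H \mapsto \min_{F \in \mc I}\type_F(H)$.
\item Let $Q$ be an abelian compact Lie group and $0 \le h,m \le \infty$. The implication
$$ K(h)_*\Phi^eF = 0 \implies K(m)_*\Phi^QF = 0 $$
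holds for all finite $Q$-spectra $F$ if and only if $\pi_0Q$ is a $p$-group and $h \ge m + \rk\,\pi_0Q$.
\end{enumerate}
\end{thm}

\subsection*{Admissible height functions}

For $H \le G$, let $T(H) = G_+\wedge_H \tE{P}$. This is a pointed $G$-space whose $K$-fixed points are equivalent to $WH_+$ if $K$ is conjugate to $H$, and are contractible otherwise. For a height function $\ul n$, define
$$ E(\ul n) = \bigvee_{(H)} T(H)\wedge E(\ul n(H)), $$
where the wedge is over conjugacy classes. Then $X$ is $E(\ul n)$-acyclic if and only if $L_{\ul n(H)}\Phi^HX \simeq \ast$ for all $H$. For abelian $p$-groups this is the Bousfield class studied in \cite{BC}. We write $L_{\ul n}$ for $E(\ul n)$-localization, and $\mc I_{\ul n}$ for the thick tensor ideal of finite $E(\ul n)$-acyclics. A finite $F$ lies in $\mc I_{\ul n}$ if and only if $K(\ul n(H))_*\Phi^HF = 0$ whenever $\ul n(H) \ge 0$.

\begin{defn}\label{defn:adm}
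A height function $\ul n$ is \emph{admissible} if it satisfies the following two conditions.
\begin{enumerate}
\item[(A1)] If $K \trianglelefteq H \le G$, with $H/K$ abelian and $\pi_0(H/K)$ a $p$-group, then $\ul n(K) \le \ul n(H)+\rk\,\pi_0(H/K)$.
\item[(A2)] Every $H$ has a neighborhood in $\Sub(G)$ on which $\ul n \le \ul n(H)$.
\end{enumerate}
A \emph{witness at $H$} is an $F \in \mc I_{\ul n}$ with $\type_F(H) = \ul n(H)+1$. We say that $\ul n$ is \emph{realizable} if it has a witness at every $H$ with $\ul n(H)<\infty$.
\end{defn}

It suffices to check (A1) when $H/K$ is a circle or a cyclic $p$-group. The restriction of an admissible height function to a subgroup is admissible.

\begin{lem}\label{lem:necessary}
Realizable height functions are admissible.
\end{lem}

\begin{proof}
Both conditions are vacuous if $\ul n(H) = \infty$. Otherwise let $F$ be a witness at $H$. Condition (A2) follows from Theorem~\ref{thm:BGH}(1). For (A1), apply Theorem~\ref{thm:BGH}(3) to $\Phi^KF$, regarded as a finite $H/K$-spectrum. This gives
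$$ \ul n(K) < \type_F(K) \le \ul n(H)+1+\rk\,\pi_0(H/K). \qedhere $$
\end{proof}

\subsection*{Finite localizations}

An \emph{idempotent algebra} is a map $S \to R$ for which the induced map $R \to R\wedge R$ is an equivalence. It is determined by its Bousfield class, and the smashing localizations are exactly the functors $R\wedge -$ \cite{BF}. Idempotent algebras are closed under arbitrary smash products, and are preserved by restriction and geometric fixed points.

Let $L^f_{\ul n}S$ be the idempotent algebra of the finite localization away from $\mc I_{\ul n}$ \cite[Thm.~4.1]{BF}. It annihilates $\mc I_{\ul n}$, and the fiber of its unit is a filtered colimit of objects of $\mc I_{\ul n}$. By the Thick Subcategory Theorem,
\begin{equation}\label{eq:PhiLf}
\Phi^HL^f_{\ul n}S \simeq L^f_{\ul n(H)}S \qquad \text{if $\ul n(H) = \infty$ or $\ul n$ has a witness at $H$.}
\end{equation}

\begin{lem}\label{lem:induce}
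If $Y \in \Sp^H$ is a witness at $H$ for the restriction of $\ul n$ to $H$, then $G_+\wedge_HY$ is a witness at $H$ for $\ul n$.
\end{lem}

\begin{proof}
The spectrum $F = G_+\wedge_HY$ is finite, and $E(\ul n)\wedge F \simeq G_+\wedge_H(E(\ul n)\wedge Y) \simeq \ast$. As an $H$-spectrum $T(H) \simeq T(H)\wedge\tE P$, so $T(H)\wedge Y \simeq T(H)\wedge\Phi^HY$. Inducing to $G$ gives
$$ T(H)\wedge F \simeq T(H)\wedge G/H_+\wedge\Phi^HY. $$
Hence $WH_+\wedge\Phi^HF \simeq WH_+\wedge WH_+\wedge\Phi^HY$. Since $WH_+$ has type $0$, the spectra $\Phi^HF$ and $\Phi^HY$ have the same type.
\end{proof}

\section{Constructing finite complexes}\label{sec:finite}

\subsection*{Smith idempotents}

The following construction is due to J.~Smith \cite[App.~C]{Ravenel}. Its application to geometric fixed points, and the treatment of $p=2$, are due to Kuhn-Lloyd \cite{KL}. We include a proof of the crude form that we need.

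\begin{lem}[Smith, Kuhn-Lloyd]\label{lem:Smith}
For each $d \ge 1$ there are an integer $k$ and an idempotent $e_d \in \ZZ_{(p)}[\Sigma_k]$ with the following property. For every finite spectrum $W$ and $0 \le i \le \infty$, the group $K(i)_*(e_dW^{\wedge k})$ is zero if $\dim K(i)_*W<d$, and is non-zero if $\dim K(i)_*W \ge (p-1)d$.
\end{lem}

\begin{proof}
Let $\lambda$ be the partition with parts $(p-1)d, (p-1)(d-1),\ldots,p-1$, and let $k$ be its size. A box with arm length $u(p-1)+w$, where $0 \le w \le p-2$, has leg length $u$ and hence hook length $up+w+1$. This is prime to $p$. We may therefore let $e_d$ be the Young symmetrizer of $\lambda$, divided by the product of the hook lengths.

Let $V$ be a free graded $\ZZ_{(p)}$-module with $a$ even and $b$ odd generators, and let $\Sigma_k$ act on $V^{\otimes k}$ with the usual signs. The summand $e_dV^{\otimes k}$ is free, so its rank may be computed rationally. By the hook theorem of Berele-Regev \cite{BR}, it is non-zero if and only if $\lambda_{a+1} \le b$, that is, $(p-1)(d-a) \le b$. This inequality fails if $a+b<d$, and holds if $a+b \ge (p-1)d$.

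Choose $V$ with $K(i)_*W \cong K(i)_*\otimes V$. If $K(i)$ is homotopy commutative, the K\"unneth isomorphism identifies $K(i)_*(W^{\wedge k})$ with $K(i)_*\otimes V^{\otimes k}$ equivariantly, and we are done. In the remaining case $p=2$ and $0<i<\infty$. Here a transposition acts by $x\otimes y \mapsto y\otimes x+v_i\,\partial y\otimes\partial x$, where $\partial$ is a $K(i)_*$-linear operation with $\partial^2 = 0$ \cite{Wurgler}. Filter $K(i)_*W$ by the image of $\partial$. The induced filtration of the tensor power is $\Sigma_k$-invariant, and the action on the associated graded is the standard one. Since applying $e_d$ is exact, the same conclusion follows.
\end{proof}

\subsection*{Descent from $\MU$}

The next proposition turns a splitting of $\MU$-modules into a finite complex.

\begin{prop}\label{prop:descent}
Let $\ul n$ be a height function with $m := \ul n(G)+1<\infty$. Let $M$ be a finite non-equivariant spectrum of type $m$, and put
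$$ B = L^f_{\ul n}S\wedge\MU\wedge M. $$
If $E\mc P_+\wedge B \to B$ has a left inverse, then $\ul n$ has a witness at $G$.
\end{prop}

\begin{proof}
Suppose there is no witness at $G$. Then all of the homology theories
$$ h_G = K(m)_*\Phi^G, \qquad h_H = K(\ul n(H))_*\Phi^H \quad (H \ne G,\ \ul n(H) \ge 0) $$
vanish on $\mc I_{\ul n}$. The hypothesis gives a self-map of $B$ which factors through $E\mc P_+\wedge B$ and is the identity on $\Phi^H$ for all proper $H$. Composing it with the unit $\eta: M \to B$, we obtain
$$ \epsilon: M \to B, \qquad \Phi^G\epsilon \simeq 0, \qquad \Phi^H\epsilon \simeq \Phi^H\eta \quad (H \ne G). $$

We now approximate $B$ by finite spectra. First, $L^f_{\ul n}S$ is a filtered colimit of finite spectra $J$ under $S$, for which the fiber of $S \to J$ lies in $\mc I_{\ul n}$. The maps $S \to J \to L^f_{\ul n}S$ are isomorphisms in each of our homology theories. Second, $\MU$ is the colimit of the ring spectra $X(q)$, the Thom spectra over $\Omega SU(q)$ \cite[Ch.~9]{Ravenel}. The maps $X(q) \to \MU$ are ring maps, and
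$$ H_*X(q) = \ZZ_{(p)}[b_1,\ldots,b_{q-1}] \subset H_*\MU, \qquad |b_i| = 2i. $$
Give $X(q)$ one cell for each monomial. Let $Y_j$ be its $2j$-skeleton, and let $r_j$ be the number of cells of $Y_j$. Since $M$ is compact, there are $J$, $q \ge 2$ and $c$ such that $\epsilon$ lifts to a map
$$ \epsilon': M \to J\wedge Y_c\wedge M. $$
The number $r_j$ is asymptotic to a positive multiple of $j^{q-1}$, so
\begin{equation}\label{eq:growth}
r_j \to \infty \quad\text{and}\quad r_{j+c}/r_j \to 1 \qquad \text{as $j \to \infty$}.
\end{equation}

By cellular approximation, the product of $X(q)$ restricts to maps $Y_j\wedge Y_c \to Y_{j+c}$. Define $\epsilon_j$ to be the composite
$$ Y_j\wedge M \xrightarrow{1\wedge\epsilon'} Y_j\wedge J\wedge Y_c\wedge M \to J\wedge Y_{j+c}\wedge M, $$
and let $W_j$ be its cofiber, a finite $G$-spectrum. Let $\iota: J\wedge Y_{j+c}\wedge M \to B$ be the evident map. Then $\iota\epsilon_j$ is the restriction to $Y_j\wedge M$ of the $\MU$-linear extension of $\epsilon$. Hence $\Phi^G(\iota\epsilon_j)$ is null, while for proper $H$ the map $\Phi^H(\iota\epsilon_j)$ is the one induced by the inclusion $Y_j \to \MU$.

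For every $i$ and $j$, the map $K(i)_*Y_j \to K(i)_*\MU$ is injective, because the cofiber of $Y_j \to \MU$ has free homology concentrated in even degrees. By the K\"unneth formula, $h_G(\iota)$ is injective, and so is $h_H(\iota\epsilon_j)$ for proper $H$. Therefore $h_G(\epsilon_j) = 0$, and $h_H(\epsilon_j)$ is injective for proper $H$. Putting $t = \dim H_*(M;\FF_p)$, we obtain
\begin{align*}
\dim h_G(W_j) & = (r_{j+c}+r_j)\dim K(m)_*M \ge r_j, \\
\dim h_H(W_j) & = (r_{j+c}-r_j)\dim K(\ul n(H))_*M \le t(r_{j+c}-r_j) \qquad (H \neq G).
\end{align*}
The last bound does not depend on $H$. By (\ref{eq:growth}), we can choose $j$ so that $d := t(r_{j+c}-r_j)+1$ satisfies $(p-1)d \le r_j$. Put
$$ F = M\wedge e_dW_j^{\wedge k}. $$
Since $\Phi^H$ is symmetric monoidal, $\Phi^HF \simeq M\wedge e_d(\Phi^HW_j)^{\wedge k}$. By Lemma~\ref{lem:Smith}, $h_H(F) = 0$ for proper $H$, and $\Phi^GF$ has type exactly $m$. So $F$ is a witness at $G$, a contradiction.
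\end{proof}

\subsection*{Nilpotence of Euler classes}

\begin{defn}
A $G$-spectrum $X$ is \emph{Euler nilpotent} if $a_V\wedge X: X \to S^V\wedge X$ is null for some finite dimensional representation $V$ with $V^G = 0$.
\end{defn}

\begin{lem}\label{lem:Euler}\quad
\begin{enumerate}
\item The Euler nilpotent spectra form a thick subcategory of $\Sp^G$, closed under smashing with arbitrary objects. They are preserved by inflation along surjections of groups.
\item A spectrum induced from a proper subgroup is Euler nilpotent.
\item A homotopy ring spectrum $A \in \Sp^G$ with $\Phi^GA \simeq \ast$ is Euler nilpotent.
\item If $E\mc P_+\wedge B$ is Euler nilpotent, then $E\mc P_+\wedge B \to B$ has a left inverse.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), only closure under extensions needs comment. If $V$ and $V'$ work for the two ends of a cofiber sequence, then $V\oplus V'$ works for the middle term.

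For each proper subgroup $N$, the Peter-Weyl theorem provides $V$ with $V^G = 0$ and $V^N \ne 0$. The restriction of $a_V$ to $N$ is null, which gives (2). It also follows that $\tE P$ is the colimit of the spheres $S^V$ with $V^G = 0$. In (3), the composite $S \to A \to S^V\wedge A$ is therefore null for some such $V$, and multiplying by $A$ shows that $a_V\wedge A$ is null.

For (4), let $\delta: \tE P\wedge B \to \Sigma E\mc P_+\wedge B$ be the connecting map. The map $a_V$ is an equivalence on the source of $\delta$, and for suitable $V$ it is null on the target. By naturality $S^V\wedge\delta$ is null, and hence so is $\delta$.
\end{proof}

\begin{lem}\label{lem:blueshift}
Let $Q$ be a compact Lie group, let $-1 \le h \le \infty$, and let $M$ be a finite spectrum of type $m<\infty$. If $Q$ is abelian and $\pi_0Q$ is a $p$-group, assume that $h<m+\rk\,\pi_0Q$. Then the $Q$-spectrum
$$ EQ_+\wedge L^f_hS\wedge\MU\wedge M $$
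is Euler nilpotent.
\end{lem}

\begin{proof}
We may assume $h \ge 0$. Put $A = L^f_hS\wedge\MU$, and let $\widehat A = \map(EQ_+,A)$ be its Borel completion. We claim that $M\wedge\Phi^Q\widehat A \simeq \ast$.

If $Q$ is not abelian, it has an irreducible complex representation $U$ of dimension at least $2$. The projective space $\mathbb P(U)$ has no $Q$-fixed points, so $\Phi^Q\map(\mathbb P(U)_+,\widehat A) \simeq \ast$. By the projective bundle theorem, $\widehat A$ is a retract of $\map(\mathbb P(U)_+,\widehat A)$. Hence $\Phi^Q\widehat A \simeq \ast$.

If $Q$ is abelian, Theorem~\ref{thm:BGH}(3) gives a finite $Q$-spectrum $F$ with $K(h)_*\Phi^eF = 0$ and $\Phi^QF$ of type at most $m$. The spectrum $F\wedge\widehat A$ is Borel complete and non-equivariantly contractible, so it is contractible. Thus $\Phi^QF\wedge\Phi^Q\widehat A \simeq \ast$, and the claim follows from the Thick Subcategory Theorem.

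By Lemma~\ref{lem:Euler}(3), the ring spectrum $\widehat A\wedge M\wedge DM$ is Euler nilpotent. Now use that $EQ_+\wedge\widehat A \simeq EQ_+\wedge A$, and that $M$ is a retract of $M\wedge DM\wedge M$.
\end{proof}

\subsection*{The Realization Theorem}

\begin{thm}\label{thm:realize}
For every compact Lie group $G$, every admissible height function $\ul n$ on $\Sub(G)$ is realizable.
\end{thm}

\begin{proof}
We may assume the theorem for the proper subgroups of $G$. By Lemma~\ref{lem:induce}, it only remains to find a witness at $G$ when $m = \ul n(G)+1$ is finite. Let $M$ and $B$ be as in Proposition~\ref{prop:descent}. By (\ref{eq:PhiLf}),
\begin{equation}\label{eq:PhiB}
\Phi^LB \simeq L^f_{\ul n(L)}S\wedge\MU\wedge M \qquad \text{for all proper subgroups $L$}.
\end{equation}
Call a family $\mc F$ \emph{good} if $E\mc F_+\wedge B$ is Euler nilpotent. By Proposition~\ref{prop:descent} and Lemma~\ref{lem:Euler}(4), it suffices to show that $\mc P$ is good. Finite unions of good families are good, because of the cofiber sequence
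$$ E\mc F_{1+} \to E(\mc F_1\cup\mc F_2)_+ \to \tE F_1\wedge E\mc F_{2+}. $$

We first show that $\mc F_{\subseteq K}$ is good for each proper subgroup $K$, assuming this for the proper subgroups of $K$. There are proper subgroups $L_1,\ldots,L_s$ of $K$ such that every $L \le K$ which is not subconjugate in $K$ to one of them satisfies
\begin{enumerate}
\item[(a)] $\ul n(L) \le \ul n(K)$, and
\item[(b)] $(G/K)^L = (G/K)^K$.
\end{enumerate}
Indeed, (a) is arranged by (A2) and Lemma~\ref{lem:cover}. For (b), add to the list the proper isotropy groups of the compact $K$-manifold $G/K$, of which there are finitely many up to conjugacy. The $G$-family $\mc F' = \bigcup_i\mc F_{\subseteq L_i}$ is good, so it suffices to show that
$$ X = (E\mc F_{\subseteq K})_+\wedge\tE F'\wedge B $$
is Euler nilpotent. Every subgroup in $\mc F_{\subseteq K} \smallsetminus \mc F'$ is conjugate to an $L \le K$ satisfying (a) and (b).

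Suppose that $K$ is not normal, so that $N = N_G(K)$ is proper. The $G$-space $Z = G\times_NE(N/K)$ maps to $E\mc F_{\subseteq K}$. A point $[g,x] \in Z$ is fixed by $L$ if and only if $gK \in (G/K)^L$. For $L$ satisfying (b), this means that $g \in N$, so $Z^L = E(N/K)$ is contractible. Checking on geometric fixed points, we find that
$$ X \simeq Z_+\wedge\tE F'\wedge B. $$
This is induced from $N$, so Lemma~\ref{lem:Euler}(2) applies.

Suppose that $K$ is normal. Put $Q = G/K$ and $h = \ul n(K)$, so that $E\mc F_{\subseteq K} \simeq EQ$. By (a) and (\ref{eq:PhiB}), the map $X \to X\wedge L^f_hS$ is an equivalence. Thus
$$ X \simeq (EQ_+\wedge L^f_hS\wedge\MU\wedge M)\wedge\tE F'\wedge L^f_{\ul n}S. $$
Condition (A1) for $K \trianglelefteq G$ is exactly the hypothesis of Lemma~\ref{lem:blueshift}. Hence $X$ is Euler nilpotent by Lemma~\ref{lem:Euler}(1). This completes the induction on $K$.

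Finally, by (A2) and Lemma~\ref{lem:cover}, there is a finite union $\mc F$ of families $\mc F_{\subseteq K}$, with each $K$ proper, such that $\ul n(L)<m$ for $L \notin \mc F$. For proper $L \notin \mc F$ we have $\Phi^LB \simeq \ast$ by (\ref{eq:PhiB}). So $E\mc P_+\wedge B \simeq E\mc F_+\wedge B$, and $\mc P$ is good.
\end{proof}

The supports of finite objects form a basis for the closed subsets of the Balmer spectrum, so the following corollary determines its topology.

\begin{cor}[Thick Subcategory Theorem]\label{cor:thick}
Let $G$ be a compact Lie group.
\begin{enumerate}
\item The assignment $\ul n \mapsto \mc I_{\ul n}$ is a bijection from admissible height functions to thick tensor ideals of finite $p$-local $G$-spectra.
\item A conjugation invariant function $f: \Sub(G) \to \{0,1,\ldots,\infty\}$ is the type function of a finite $G$-spectrum if and only if it is locally constant and satisfies the inequalities \textup{(A1)}.
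\end{enumerate}
\end{cor}

\begin{proof}
For a thick tensor ideal $\mc I$, the height function $\min_{F \in \mc I}\type_F-1$ is realizable, hence admissible. Conversely, if $\ul n$ is admissible, then $\min_{F \in \mc I_{\ul n}}\type_F = \ul n+1$ by Theorem~\ref{thm:realize}. So (1) follows from Theorem~\ref{thm:BGH}(2).

The conditions in (2) are necessary by Theorem~\ref{thm:BGH}(1) and Lemma~\ref{lem:necessary}. If they hold, then $f-1$ is admissible. A witness $F_H$ at $H$ satisfies $\type_{F_H} \ge f$, with equality in a neighborhood of $H$. The set where $f$ is finite is compact, so a finite wedge of witnesses has type function $f$.
\end{proof}

\section{Chromatic localizations}\label{sec:smash}

\subsection*{The equivariant Smash Product Theorem}

The non-equivariant theorem of Hopkins-Ravenel \cite{Ravenel} says that $L_hS$ is an idempotent algebra. We need two standard comparisons with the finite localization. For $h \le N<\infty$,
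\begin{equation}\label{eq:compare}
L^f_hS\wedge L_NS \simeq L_hS \qquad\text{and}\qquad \MU\wedge L^f_hS \xrightarrow{\simeq} \MU\wedge L_hS.
\end{equation}
The first holds because both sides are idempotent algebras with the Bousfield class of $K(0)\vee\cdots\vee K(h)$. The second is the telescope conjecture for $\MU$-modules (see \cite{Hovey}).

\begin{lem}\label{lem:eD}
Let $\ul n$ be admissible, and let $D = \{H : \ul n(H)<\infty\}$. There is a map $e_D \to S$ in $\Sp^G$ such that $\Phi^He_D \to S$ is an equivalence for $H \in D$, and $\Phi^He_D \simeq \ast$ for $H \notin D$.
\end{lem}

\begin{proof}
The height function $\ul d$ which is $-1$ on $D$ and $\infty$ elsewhere is admissible, hence realizable. By (\ref{eq:PhiLf}), we may take $e_D$ to be the fiber of $S \to L^f_{\ul d}S$.
\end{proof}

\begin{thm}[Smash Product Theorem]\label{thm:smash}
Let $G$ be a compact Lie group and $\ul n$ a height function on $\Sub(G)$. The following are equivalent.
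\begin{enumerate}
\item $\ul n$ is admissible.
\item $\ul n$ is realizable.
\item $L_{\ul n}$ is smashing.
\end{enumerate}
When they hold, $\Phi^HL_{\ul n}X \simeq L_{\ul n(H)}\Phi^HX$ for all $X \in \Sp^G$ and $H \le G$.
\end{thm}

\begin{proof}
The equivalence of (1) and (2) is Lemma~\ref{lem:necessary} together with Theorem~\ref{thm:realize}.

Assume (2). For non-zero $F \in \mc I_{\ul n}$, let $D(F)$ be the set of subgroups at which $\type_F$ is finite. Since $\type_F$ is locally constant on a compact space, it has a largest finite value $N(F)$. Apply Lemma~\ref{lem:eD} to the admissible function $\type_F-1$, and let $R_F$ be the cofiber of $e_{D(F)}\wedge\Gamma_{N(F)}S \to S$. Then
$$ \Phi^HR_F \simeq \begin{cases} L_{N(F)}S, & H \in D(F), \\ S, & H \notin D(F). \end{cases} $$
In particular $R_F$ is an idempotent algebra, and hence so is
$$ R = L^f_{\ul n}S\wedge\bigwedge_FR_F, $$
where $F$ runs over a set of representatives. If $\ul n(H) = \infty$, then $H$ lies in no $D(F)$, and $\Phi^HR \simeq S$. If $\ul n(H)<\infty$, then $H$ lies in some $D(F)$ by realizability, and $N(F)>\ul n(H)$ for every such $F$. By (\ref{eq:PhiLf}) and (\ref{eq:compare}), $\Phi^HR \simeq L_{\ul n(H)}S$. Thus $R$ and $E(\ul n)$ have the same acyclics, and $L_{\ul n} \simeq R\wedge-$. This proves (3) and the final assertion.

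Assume (3), and put $R = L_{\ul n}S$. Testing on spectra $T(H)\wedge Y$ with $Y \in \Sp$, we see that the idempotent algebra $\Phi^HR$ has the same acyclics as $E(\ul n(H))$. So $\Phi^HR \simeq L_{\ul n(H)}S$. It follows that (3) also holds for the restriction of $\ul n$ to any subgroup. By induction on $G$ and Lemma~\ref{lem:induce}, it only remains to find a witness at $G$ when $m = \ul n(G)+1$ is finite. With $M$ and $B$ as in Proposition~\ref{prop:descent}, consider the composite
$$ E\mc P_+\wedge B \to B \to R\wedge\MU\wedge M, $$
where the second map is induced by $L^f_{\ul n}S \to R$. On $\Phi^H$ for proper $H$, it is an equivalence by (\ref{eq:PhiLf}) and (\ref{eq:compare}). On $\Phi^G$ both ends are contractible, since $L_{m-1}M \simeq \ast$. So the composite is an equivalence, and Proposition~\ref{prop:descent} provides the witness.
\end{proof}

\section{Chromatic convergence}\label{sec:conv}

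\subsection*{The $\MU$-homology of the chromatic tower of a space}

The map $\Gamma_nS \to \Gamma_{n-1}S$ is zero on $\MU$-homology, and this is the starting point of the proof of the classical convergence theorem. We show that, in a range of degrees, the same is true with the sphere replaced by any suspension spectrum. The unstable input is the following theorem.

\begin{thm}[Wilson {\cite[Thm.~5.4]{Wilson}}]\label{thm:Wilson}
For a pointed CW complex $Z$, the map $\BP^k(Z) \to \BPn^k(Z)$ is surjective for $k \le 2(1+p+\cdots+p^n)$.
\end{thm}

Since $\BP$ is a summand of $\MU$, the same holds for $\MU^k(Z) \to \BPn^k(Z)$.

\begin{prop}\label{prop:ghost}
Let $Z$ be a pointed space and $X = \Sigma^\infty Z$. For $n \ge 0$ and $j \le n$, the map
$$ \MU_j(\Gamma_nX) \to \MU_j(\Gamma_{n-1}X) $$
is zero.
\end{prop}

\begin{proof}
For $n=0$ the source is torsion and the target is torsion free. It remains to treat $\Gamma_{n+1}X \to \Gamma_nX$ for $n \ge 0$ and $j \le n+1$. Since $\Gamma_n$ preserves colimits, we may assume that $Z$ is a finite complex. Put $k = j+n+1$, so that $k \le 2n+2$.

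Call an $\MU$-module $A$ \emph{decomposable} if the product map
$$ \bigoplus_a \MU^{k+a}(Z)\otimes\pi_aA \to A^k(Z) $$
is surjective. The following modules are decomposable.
\begin{enumerate}
\item[(i)] $\Sigma^a\BPn$, if $k+a \le 2(1+p+\cdots+p^n)$. This is Theorem~\ref{thm:Wilson}.
\item[(ii)] Any $A$ with $\pi_*A$ Landweber exact. In this case $\MU^*(Z)\otimes_{\MU^*}A^* \cong A^*(Z)$ \cite{Landweber}.
\item[(iii)] Any filtered colimit of decomposable modules, since $Z$ is finite.
\item[(iv)] The middle term of a cofiber sequence $A' \to A \to A''$ of modules, if $A'$ and $A''$ are decomposable and $\pi_*A \to \pi_*A''$ is surjective. Indeed, write the image in $(A'')^k(Z)$ of a class $x$ as a sum of products, and lift the coefficients to $\pi_*A$. The resulting sum differs from $x$ by a class coming from $(A')^k(Z)$.
\end{enumerate}

By the Localization Theorem \cite[Thm.~7.5.2]{Ravenel},
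\begin{equation}\label{eq:local}
\pi_*\Sigma^{n+1}\Gamma_n\MU \cong \MU_*/(p^\infty,v_1^\infty,\ldots,v_n^\infty).
\end{equation}
Let $Y$ be the Brown-Comenetz dual of $\Sigma^{n+1}\Gamma_n\MU$. It is an $\MU$-module, and
$$ Y^k(Z) \cong \Hom(\MU_j(\Gamma_nX),\ZZ/p^\infty). $$
By (\ref{eq:local}), the homotopy groups of $\Gamma_{n+1}\MU$ and $\Gamma_n\MU$ lie in degrees of opposite parity. So the dual of $\Gamma_{n+1}\MU \to \Gamma_n\MU$ is an $\MU$-module map out of $Y$ which is zero on homotopy groups. It therefore annihilates all products in $Y^k(Z)$. Thus it suffices to prove that $Y$ is decomposable.

Write $\MU_* = P[y_1,y_2,\ldots]$, where $P = \ZZ_{(p)}[v_1,\ldots,v_n]$ and $\BPn = \MU/(y_1,y_2,\ldots)$. Put $\widehat P = \ZZ_p[v_1,\ldots,v_n]$ and
$$ d = |v_1|+\cdots+|v_n| = 2(1+p+\cdots+p^n)-(2n+2). $$
The Pontryagin dual of $P/(p^\infty,\ldots,v_n^\infty)$ is $\Sigma^d\widehat P$. Hence
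$$ Y_* \cong \Hom_P(\MU_*,\Sigma^d\widehat P) = \prod_\alpha\widehat P\,\xi_\alpha, $$
where the product is taken degreewise, and $\xi_\alpha$ is dual to the monomial $y^\alpha$ and has degree $d-|y^\alpha|$. Let $Y'_* = \bigoplus_\alpha P\,\xi_\alpha$, an $\MU_*$-submodule of $Y_*$.

We realize $Y'_*$ by a decomposable module. Put
$$ A_i = \Sigma^{|y_i|}\MU/y_i^\infty = \varinjlim_l\Sigma^{-(l-1)|y_i|}\MU/y_i^l. $$
Using the maps $\MU/y_i \to A_i$, define
$$ Y' = \Sigma^d\varinjlim_s\; A_1\wedge_{\MU}\cdots\wedge_{\MU}A_s\wedge_{\MU}\MU/(y_{s+1},y_{s+2},\ldots). $$
Since the $y_i$ form a regular sequence, $\pi_*Y' \cong Y'_*$. The module $\Sigma^{-(l-1)|y_i|}\MU/y_i^l$ is a finite iterated extension of non-positive even suspensions of $\MU/y_i$. So $Y'$ is obtained by filtered colimits from finite iterated extensions of modules $\Sigma^a\BPn$, with $a \le d$ even. Since $k+d \le 2(1+p+\cdots+p^n)$, the module $Y'$ is decomposable by (i), (iii) and (iv).

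As $Y'_*$ is free over $P$, we have
$$ \Ext^s_{\MU_*}(Y'_*,Y_*) \cong \Ext^s_P(Y'_*,\Sigma^d\widehat P) = 0 \qquad (s>0). $$
By the universal coefficient spectral sequence \cite[Thm.~IV.4.1]{EKMM}, the inclusion $Y'_* \subset Y_*$ is induced by a module map $Y' \to Y$. Let $Y''$ be its cofiber, so that $Y''_* = Y_*/Y'_*$.

We check that $Y''_*$ is Landweber exact. Put $v_0 = p$ and $I_i = (v_0,\ldots,v_{i-1})$. For $0 \le i \le n+1$, the map
$$ Y'_*/I_i = \bigoplus_\alpha(P/I_i)\,\xi_\alpha \to \prod_\alpha(\widehat P/I_i)\,\xi_\alpha = Y_*/I_i $$
is injective. For $i \le n$, multiplication by $v_i$ is injective on $Y_*/I_i$, and the snake lemma shows that it is injective on $Y''_*/I_i$. For $i = n+1$ the displayed map is an isomorphism, because only finitely many $\xi_\alpha$ lie in each degree. So $Y''_*/I_{n+1} = 0$, and $Y''_*$ is Landweber exact. By (ii) and (iv), $Y$ is decomposable.
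\end{proof}

\subsection*{Convergence for suspension spectra}

\begin{thm}\label{thm:susp}
Let $Z$ be a pointed space and $X = \Sigma^\infty Z$.
\begin{enumerate}
\item The map $\pi_jX \to \pi_jL_nX$ is injective for $j \le n$.
\item For each $j \in \ZZ$ and $m \ge 0$ there is an $N \ge m$, independent of $Z$, such that $\pi_j\Gamma_NX \to \pi_j\Gamma_mX$ is zero.
\item The map $X \to \varprojlim_nL_nX$ is an equivalence.
\end{enumerate}
\end{thm}

\begin{proof}
Let $I$ be the fiber of $S \to \MU$. The smash power $I^s$ has no homotopy below degree $s$, and $\MU\wedge I^s$ is a wedge of spectra $\Sigma^a\MU$ with $a \ge s$. By Proposition~\ref{prop:ghost}, the map
\begin{equation}\label{eq:ghost}
\MU_j(I^s\wedge\Gamma_nX) \to \MU_j(I^s\wedge\Gamma_{n-1}X)
\end{equation}
is zero whenever $n \ge 0$ and $j \le n+s$.

Let $N \ge 0$, $j \le N$ and $x \in \pi_j\Gamma_NX$. We claim that, for $0 \le s \le N+1$, the image of $x$ in $\pi_j\Gamma_{N-s}X$ lifts to a class
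$$ x_s \in \pi_j(I^s\wedge\Gamma_{N-s}X). $$
Take $x_0 = x$. Given $x_s$ with $s \le N$, its image in $\pi_j(I^s\wedge\Gamma_{N-s-1}X)$ has trivial $\MU$-Hurewicz image by (\ref{eq:ghost}). So this image lifts to a class $x_{s+1}$, which proves the claim.

The class $x_{N+1}$ lies in $\pi_j(I^{N+1}\wedge X) = 0$. So $\pi_j\Gamma_NX \to \pi_jX$ is zero, which proves (1).

For (2), recall that $L_mS$ lies in the thick subcategory generated by spectra of the form $\MU\wedge Y$. This is the form in which Hopkins and Ravenel prove their Smash Product Theorem \cite[Ch.~8]{Ravenel}. It implies that $I^s\wedge L_mS \to L_mS$ is null for all large $s$. Choose such an $s$ with $s>j$, and put $N = m+s$. Since $\pi_j(I^s\wedge X) = 0$, the class $x_s \in \pi_j(I^s\wedge\Gamma_mX)$ is the boundary of a class in $\pi_{j+1}(I^s\wedge L_mX)$. That class maps to zero in $\pi_{j+1}L_mX$. Hence $x$ maps to zero in $\pi_j\Gamma_mX$.

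By (2), the towers $\{\pi_j\Gamma_nX\}_n$ are pro-trivial. So $\varprojlim_n\Gamma_nX \simeq \ast$, which is (3).
\end{proof}

\begin{rmk}
The range in (1) is optimal for every $n$ and $p$. The space $K(\ZZ/p,n+1)$ is $E(n)$-acyclic by Ravenel-Wilson \cite{RW}, and its stable homotopy group in degree $n+1$ is $\ZZ/p$.
\end{rmk}

\subsection*{Equivariant chromatic convergence}

For a pointed $G$-space $Z$, the tom Dieck splitting \cite[Sec.~V.11]{LMS} is a natural equivalence
\begin{equation}\label{eq:tD}
(\Sigma^\infty Z)^G \simeq \bigvee_{(H)}\Sigma^\infty(S^{\mathrm{Ad}(WH)}\wedge Z^H)_{hWH},
\end{equation}
where $\mathrm{Ad}$ denotes the adjoint representation. The right-hand side is a suspension spectrum. That this splitting reduces equivariant convergence to a non-equivariant question is an observation of Carrick (see \cite[Sec.~7]{BC}). We need a small variant of it, to allow infinite heights.

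\begin{lem}\label{lem:tD}
Let $e_D \to S$ be as in Lemma~\ref{lem:eD}. For every pointed $G$-space $Z$, the spectrum $(e_D\wedge\Sigma^\infty Z)^G$ is a suspension spectrum.
\end{lem}

\begin{proof}
Let $\theta_Z$ be the composite of $(e_D\wedge\Sigma^\infty Z)^G \to (\Sigma^\infty Z)^G$ with the projection onto the summands of (\ref{eq:tD}) with $H \in D$. We show that $\theta_Z$ is an equivalence. Its source and target preserve colimits in $Z$, so it suffices to treat $Z = G/H_+$, and we induct on $H$. In the cofiber sequence
$$ G_+\wedge_HE\mc P_+ \to G/H_+ \to T(H), $$
the first term is built from orbits of proper subgroups of $H$. So it suffices to treat $Z = T(H)$. If $H \in D$, both maps defining $\theta_Z$ are equivalences. If $H \notin D$, the source and target are both contractible.
\end{proof}

\begin{thm}[Chromatic Convergence Theorem]\label{thm:conv}
Let $G$ be a compact Lie group, and let $\ul n_0 \le \ul n_1 \le \cdots$ be admissible height functions, each of which takes finitely many values. The following are equivalent.
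\begin{enumerate}
\item $\min_H\ul n_i(H) \to \infty$ as $i \to \infty$.
\item For every pointed $G$-space $Z$ and every finite $G$-spectrum $F$, the spectrum $X = F\wedge\Sigma^\infty Z$ satisfies
$$ X \xrightarrow{\simeq} \varprojlim_iL_{\ul n_i}X. $$
\end{enumerate}
\end{thm}

The hypothesis on values is automatic if $G$ is finite. By (A2) and compactness, it is also automatic if the $\ul n_i$ never take the value $\infty$.

\begin{proof}
Assume (1). The spectra for which the tower converges form a thick subcategory, and $F$ lies in the thick subcategory generated by the orbits. So we may take $X = \Sigma^\infty Z$. Let $\Gamma_{\ul n}X$ denote the fiber of $X \to L_{\ul n}X$. It suffices to show that the towers $\{\pi^H_j\Gamma_{\ul n_i}X\}_i$ are pro-trivial. By Theorem~\ref{thm:smash} these localizations commute with restriction, so we may take $H = G$.

Fix $i$ and $j$. Let $D$ be the set on which $\ul n_i$ is finite, and let $m \ge 0$ bound its finite values. For $l \ge 0$, let $\ul d_l$ be the admissible function which is $l$ on $D$ and $\infty$ elsewhere. Comparing geometric fixed points gives $\Gamma_{\ul d_l}S \simeq \Gamma_lS\wedge e_D$. Since fixed points preserve colimits,
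$$ (\Gamma_{\ul d_l}X)^G \simeq \Gamma_l\big((e_D\wedge X)^G\big), $$
compatibly in $l$. By Lemma~\ref{lem:tD} and Theorem~\ref{thm:susp}(2), there is an $N \ge m$ for which $\pi^G_j\Gamma_{\ul d_N}X \to \pi^G_j\Gamma_{\ul d_m}X$ is zero. Choose $i' \ge i$ with $\min\ul n_{i'} \ge N$. Then
$$ \ul n_i \le \ul d_m \le \ul d_N \le \ul n_{i'}, $$
so $\pi^G_j\Gamma_{\ul n_{i'}}X \to \pi^G_j\Gamma_{\ul n_i}X$ is zero. This proves (2).

Suppose that (1) fails. Then there are an integer $m \ge 0$ and subgroups $H_l$ with $\ul n_l(H_l) \le m$ for all $l$. Let $M$ be a finite pointed complex of type $m+1$, and put $X_l = \Sigma^\infty T(H_l)\wedge M$. We have $L_{\ul n_i}X_l \simeq \ast$ for $l \ge i$, so
$$ L_{\ul n_i}\bigvee_lX_l \simeq \prod_lL_{\ul n_i}X_l. $$
If (2) held, passing to the limit would show that $\bigvee_lX_l \to \prod_lX_l$ is an equivalence. But (\ref{eq:tD}) gives $X_l^G \simeq \Sigma^{\dim WH_l}\Sigma^\infty M$, and $\dim WH_l \le \dim G$. So there is a degree $j$ in which infinitely many of the groups $\pi^G_jX_l$ are non-zero, a contradiction.
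\end{proof}

\begin{rmk}
The hypothesis on values cannot be dropped. Let $G$ be the circle. Put $\ul n_i(G) = \infty$ and $\ul n_i(C_k) = \max(i,k')$, where $k'$ is the prime-to-$p$ part of $k$. These functions are admissible and satisfy (1). Let $U = \bigvee_{a \ge 0}S^a$ and $X = \bigvee_{p\nmid k}\Sigma^\infty T(C_k)\wedge U$. Then
$$ (\Gamma_{\ul n_i}X)^G \simeq \bigvee_{p\nmid k}\Sigma\Gamma_{\max(i,k)}\Sigma^\infty U. $$
The corresponding tower of products has trivial limit, by Theorem~\ref{thm:susp}. The cofiber of the map from the wedge to the product does not depend on $i$. It is non-zero, because $\Gamma_kS$ is not connective by (\ref{eq:local}), and so $\pi_0\Gamma_k\Sigma^\infty U \ne 0$ for every $k \ge 1$. Hence the tower of $X$ does not converge.
\end{rmk}

\section{The case of $G = O(2)$}\label{sec:O2}

We illustrate the results at $p=2$. Up to conjugacy, the subgroups of $O(2)$ are the rotation groups $C_k$ and the dihedral groups $D_k$ of order $2k$ (for $k \ge 1$), together with $SO(2)$ and $O(2)$. The only accumulation in the space of conjugacy classes comes from $C_k \to SO(2)$ and $D_k \to O(2)$. Listing the cyclic and circle subquotients, we find from Theorem~\ref{thm:smash} that $L_{\ul n}$ is smashing if and only if, for all $k$ and $a$,
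\begin{align*}
\ul n(C_k) & \le \ul n(C_{2^ak})+1, & \ul n(C_k) & \le \ul n(D_k)+1, & \ul n(D_k) & \le \ul n(D_{2k})+1, \\
\ul n(C_k) & \le \ul n(SO(2)), & \ul n(SO(2)) & \le \ul n(O(2))+1,
\end{align*}
and $\ul n(D_k) \le \ul n(O(2))$ for all but finitely many $k$.

\begin{ex}
Fix $s \ge 0$. Put $f(D_{2^a}) = \max(s-a,0)$, and let $f$ vanish on all other conjugacy classes. By Corollary~\ref{cor:thick}, there is a finite $O(2)$-spectrum $F$ such that $\Phi^{D_1}F$ has type $s$ and $\Phi^{O(2)}F$ has type $0$. On the other hand, the conditions above show that $\Phi^{D_1}F \simeq \ast$ forces $\Phi^{O(2)}F \simeq \ast$ for every finite $F$. Thus the mod $2$ Smith theorem holds for the pair $D_1<O(2)$, but it has no chromatic refinement with a finite loss of height.
\end{ex}

\end{document}
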